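\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[a4paper,width=16.5cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\Ec}{\mathscr E}
\newcommand{\oL}{\mathcal L}
\newcommand{\oG}{\mathcal G}
\newcommand{\oD}{\mathcal D}
\newcommand{\oV}{\mathcal V}
\newcommand{\oF}{\mathcal F}
\newcommand{\oZ}{\mathcal Z}
\newcommand{\oC}{\mathcal C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sk}{\mathsf k}
\newcommand{\sg}{\mathsf g}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
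\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ud}{\underline d}
\newcommand{\dbar}{\overline\partial}
\newcommand{\dA}{\,\mathrm dA}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pv}{pv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Re}{\operatorname{Re}}

\title[Analyticity and fluctuations of the Green energy]{Analyticity and sharp fluctuations for the Green energy of determinantal point processes on Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Ec_N$ be the Green energy of the Bergman determinantal point process with $N$ points on a compact Riemann surface. We prove that $\bE(e^{t\Ec_N})$ has no zero in a complex disc independent of $N$, and we expand its logarithm there up to $O(N^{-1/2})$. For $k\geq2$ the $k$-th cumulant is thus a universal multiple of $N$ up to $O(C^kk!)$. The central limit theorem holds with the Berry--Esseen rate $N^{-1/2}$, and it persists at all inverse temperatures $\beta$ near $2$. For the Coulomb gas on the sphere we obtain, near $\beta=2$, the analyticity of the free energy and the logarithmic term predicted by Jancovici--Manificat--Pisani.
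\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Determinantal point processes go back to Ginibre's work on Gaussian matrices \cite{Gin} and to Macchi's description of fermions \cite{Mac}. In two real dimensions, the basic examples are Coulomb gases at the inverse temperature $\beta=2$. Tilting such a process by its own energy changes the temperature. The cumulants of the energy are therefore the derivatives of the free energy at $\beta=2$, and a sharp bound for all of them rules out a phase transition at this point. In this paper we prove such a bound on compact Riemann surfaces.

\medskip

Let $X$ be a compact connected Riemann surface of genus $g$ and put $\chi:=2-2g$. Let $(\oL,\fh)$ be a holomorphic line bundle with a smooth Hermitian metric of positive curvature, and let $\omega:=c_1(\oL,\fh)/\deg\oL$. For $n$ large, $H^0(X,\oL^n)$ has dimension $N=n\deg\oL+1-g$. If $s_1,\dots,s_N$ is an orthonormal basis, the \textit{Bergman determinantal point process} is the probability measure
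$$\bP_N:=\frac1{N!}\big|\det\big(s_i(x_j)\big)\big|_\fh^2\,\omega(x_1)\cdots\omega(x_N)$$
on $X^N$. The Green function is determined by $\frac i\pi\partial\dbar G(x,\cdot)=\delta_x-\omega$ and $\int G(x,\cdot)\,\omega=0$, and the \textit{Green energy} is
$$\Ec_N:=\sum_{i\neq j}G(x_i,x_j).$$
Wu \cite{Wu} proved that $\Ec_N$ satisfies a central limit theorem, with
\begin{equation}\label{wu}
\bE(\Ec_N)=\frac12N\log N+O(N),\qquad \Var(\Ec_N)=\Big(\log2-\frac{\pi^2}{24}\Big)N+O(\log^2N).
\end{equation}

Give $X$ the conformal metric with area form $\omega$. Denote by $\dist$, $\Delta_X\geq0$ and $\sk$ its distance, Laplacian and Gauss curvature, and put $\|u\|_D^2:=\int|\nabla u|^2\omega$. Let
$$\varrho(x):=\lim_{y\to x}\big(G(x,y)-\log\dist(x,y)\big),\qquad\bar\varrho:=\int\varrho\,\omega,$$
and let $v$ be the solution with mean zero of $\Delta_Xv=\sk-2\pi\chi$. Here is our main result.

\begin{theorem}\label{thm-main}
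There are holomorphic functions $f_0,f_1$ near $0\in\C$, independent of $(X,\oL,\fh)$, with the following property. For every $(X,\oL,\fh)$ there are $t_0>0$ and $N_0$ such that, for $N\geq N_0$, the function $\bE(e^{t\Ec_N})$ has no zero in the complex disc $|t|\leq t_0$, and uniformly in this disc
\begin{align*}
\log\bE(e^{t\Ec_N})={}&\frac t2N\log N+\big(f_0(t)-t\bar\varrho\big)N+\chi f_1(t)+\frac12\log(1+t)\\
&+\frac t{8\pi}\|\varrho\|_D^2-\frac t{8\pi(1+t)}\|v+\varrho\|_D^2+O(N^{-1/2}).
\end{align*}
\end{theorem}

For real $s$ near $0$, let $\bP_{N,s}$ be the probability measure proportional to $e^{s\Ec_N}\bP_N$. It is a Coulomb gas at $\beta=2+2s$. In positive genus it retains the theta-function factor of the bosonization formula for $\bP_N$. Let $\kappa_{k,s}$ be the $k$-th cumulant of $\Ec_N$ under $\bP_{N,s}$, let $Y_{N,s}:=(\Ec_N-\kappa_{1,s})/\sqrt{\kappa_{2,s}}$, and let $\Phi$ be the standard normal distribution function.

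\begin{corollary}\label{cor-clt}
We have $f_0''(0)=\log2-\pi^2/24$. There are $t_1,c,C>0$ such that for all real $|s|\leq t_1$ and all large $N$,
\begin{enumerate}
\item $\big|\kappa_{k,s}-f_0^{(k)}(s)N\big|\leq C^kk!$ for every $k\geq2$, and $f_0''(s)\geq c$;
\item $\sup_x\big|\bP_{N,s}(Y_{N,s}\leq x)-\Phi(x)\big|\leq CN^{-1/2}$;
\item for $0\leq x\leq c\sqrt N$ and both signs,
$$\Big|\log\frac{\bP_{N,s}(\pm Y_{N,s}\geq x)}{1-\Phi(x)}\Big|\leq C\,\frac{1+x^3}{\sqrt N}.$$
\end{enumerate}
\end{corollary}

The factor $k!$ cannot be improved; see Section \ref{sec-rem}. For the round sphere the theorem takes the following form.

\begin{corollary}\label{cor-sphere}
Let $\sigma$ be the uniform probability measure on the unit sphere of $\mathbb R^3$. There are holomorphic functions $A,B$ near $2$ such that, uniformly for $\beta$ near $2$,
\begin{align*}
\log\frac1{N!}\int\prod_{i<j}|x_i-x_j|^\beta\dd\sigma^{\otimes N}={}&\frac\beta2\Big(\log2-\frac12\Big)N^2+\Big(\frac\beta4-1\Big)N\log N\\
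&+A(\beta)N-\frac16\log N+B(\beta)+O(N^{-1/2}).
\end{align*}
\end{corollary}

The closest earlier work is \cite{Wu}. The central limit theorem is obtained there from the bound $|\kappa_{k,0}|\leq C_kN\log^kN$, with unspecified $C_k$, and it concerns $s=0$ only. From that paper we use only the variance in \eqref{wu}, to know that $f_0''(0)>0$. This constant is the specific heat of the planar plasma at $\beta=2$, computed by Jancovici \cite{Jan}. Quantitative limit theorems for short-range functionals of determinantal processes can be found in \cite{CXY,Fen}, and singular linear statistics on the sphere are treated in \cite{CGX}.

Jancovici--Manificat--Pisani \cite{JMP} predicted that the coefficient of $\log N$ in the free energy is topological and independent of $\beta$. Predictions for the constant term are due to Zabrodin--Wiegmann \cite{ZW} and, on curved surfaces, to Can--Laskin--Wiegmann \cite{CLW} and Ferrari--Klevtsov \cite{FK}. At $\beta=2$ such expansions are proved on Riemann surfaces in \cite{Bou,KMMW,SY}. For general $\beta$, the expansion in the plane is known up to the term of order $N$ \cite{AS,BBNY,LS}. Boursier--Lebl\'e \cite{BL} recently established a fluid phase of the planar plasma at high temperature. To our knowledge, neither the analyticity near $\beta=2$ nor the terms of order $\log N$ and $1$ at these temperatures were known.

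\medskip

The difficulty is that $G$ has long range, so that the naive expansion in $t$ is not absolutely summable. We write the long-range part of $G$ as the covariance of a Gaussian field, and move this field from the weight of the sections into the operator $\dbar$. Apart from an explicit anomaly, the field then enters only through a random $1$-form. In a suitable gauge the covariance of this form decays exponentially, up to a term of finite rank, and a cluster expansion converges.

Several ideas in this scheme are borrowed. The change of variables is a version of Coleman's correspondence with the Thirring model \cite{Col}; see \cite{CJ} for Dirac operators in Coulomb systems. The anomaly is that of Quillen \cite{Qui}. Renormalized determinants and decoupling parameters come from constructive field theory \cite{GJS,Sei}, and Gaussian representations were used to prove Debye screening in \cite{BF}.

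\medskip
\noindent\textbf{Some notation.}
Constants $C,c,p$ may change from line to line and may depend on $(X,\oL,\fh)$, but not on $N$ or $t$. \textit{Universal} means independent of $(X,\oL,\fh)$ and $N$. We write $\B(S,r)$ for the $r$-neighbourhood of $S$, $\|\cdot\|_p$ for Schatten norms, and $\det_3(1+B):=\det\big((1+B)e^{-B+B^2/2}\big)$; see \cite{Sim}. We fix a smooth function $\vartheta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\section{Preliminaries on the Bergman kernel and the heat kernel}

Put $M:=n\deg\oL=N-\chi/2$ and multiply the metric of $X$ by $M$. The new area form $\mu:=M\omega$ is the curvature form of $E:=\oL^n$. From now on, norms and balls refer to the new metric, unless they are called \textit{macroscopic}. Let $d$ be the new distance, $\ud:=\min(d,1)$ and $\Delta:=\Delta_X/M$. We always take $N$ large.

The \textit{flat model} is $\C$ with Lebesgue measure and the trivial bundle $E$ with $|1|^2=e^{-\pi|x|^2}$. Its objects are marked by $\flat$. The letter $Y$ stands for either $X$ or $\C$. These spaces have uniformly bounded geometry, and balls of radius $r$ have area at most $Cr^2$. Fix a maximal $1$-separated set $\Lambda\subset Y$ and a partition of unity $(\theta_q)_{q\in\Lambda}$, with $\theta_q$ supported in $\B(q,2)$ and uniformly bounded derivatives.

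We write formulas in a holomorphic coordinate and a holomorphic frame $e$ of $E$. Then $\mathrm dA$ is the Lebesgue measure of the coordinate, $\delta$ is the Dirac kernel for $\mathrm dA$, and $\nu$ is the density of $|e|^2\mu$. Absolute values of sections and kernels denote their pointwise norms.

At each $q\in X$, polynomial changes of coordinate and frame give a \textit{normal chart}, in which
$$|e|^2=e^{-M\varphi(x/\sqrt M)},\qquad\varphi(z)=\pi|z|^2-\frac\pi8\sk(q)|z|^4+O(|z|^5).$$
With $\eta:=\frac\pi8|x|^4-\frac12|x|^2$, we have for $|x|\leq M^{1/5}$, also after differentiation,
\begin{equation}\label{chart}
\frac{\mu}{\mathrm dA}=1-\frac{\sk(q)}{2M}|x|^2+O\Big(\frac{(1+|x|)^3}{M^{3/2}}\Big),\qquad
\frac\nu{\nu^\flat}=1+\frac{\sk(q)}M\eta+O\Big(\frac{(1+|x|)^8}{M^{3/2}}\Big).
\end{equation}

Let $P$ be the Bergman projection of $L^2(\mu)$ and $K(x,y)$ its kernel. Let $R(x,y)$ be the kernel, with respect to $\mathrm dA$, of the operator giving the solution of $\dbar u=\alpha$ orthogonal to $H^0(X,E)$. Put
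$$\widetilde R(x,y):=\overline{R(y,x)},\qquad T(x,y):=\int\widetilde R(x,w)R(w,y)\,\nu(w)\dA(w),$$
$$\oG:=\begin{pmatrix}K&R\\ \widetilde R&-T\end{pmatrix},\qquad\oD:=\begin{pmatrix}\nu&-\partial\\ \dbar&0\end{pmatrix}.$$
The relations $\dbar P=0$, $\dbar R=1$, $R\dbar=1-P$ and $PR=0$ give
\begin{equation}\label{inverse}
\oD\oG=\oG\oD=\delta.
\end{equation}
Intrinsically, $\oG$ is a section of $V\boxtimes\overline V$, where $V:=E\oplus(\overline E{}^*\otimes\Lambda^{0,1})$. The only entry of $\oD$ that depends on the metrics is $\nu$. In the flat model, $K^\flat=e^{\pi x\overline y}$ and $R^\flat=e^{\pi(x-y)\overline y}/(\pi(x-y))$.

We use three standard facts. First, $|K|\leq Ce^{-cd}$ \cite{Ber,MM2}. Second, $\|R\|_{L^2\to L^2}\leq C$ by H\"ormander's estimate. Third, in every macroscopic $C^j$ norm \cite[Section 4.1]{MM},
\begin{equation}\label{tyz}
|K(x,x)|=1+\frac{\sk(x)}{4\pi M}+O(M^{-2}).
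\end{equation}

For small $t\in\C$, put
$$\tau:=-\frac t{1+t},\qquad c_j:=-(-\tau)^j,\qquad\text{so that}\quad\sum_{j\geq1}c_j=-t.$$
Let $p_s$ be the kernel of $e^{-s\Delta}$, and let $(\lambda_\alpha,\varepsilon_\alpha)$ be an orthonormal eigenbasis of the Hodge Laplacian on $(0,1)$-forms. Define
$$W:=2\pi\sum_{j\geq1}c_j\int_0^jp_s\dd s,\qquad\Gamma(x,y):=\pi\tau\sum_\alpha e^{-\lambda_\alpha}\varepsilon_\alpha(x)\overline{\varepsilon_\alpha(y)}.$$
Thus $\Gamma$ is $\pi\tau$ times the heat kernel on forms at time $1$, which also defines $\Gamma^\flat$.

We shall cut and interpolate these objects, so we introduce a class that is stable under such operations.

\begin{definition}
A \textit{datum} on an open set $U\subset Y$ is a tuple $\sD=(\oG,\nu,W,\Gamma,\bb)$. The first four entries are of the same types as above, with no reality or symmetry condition, and $\bb=(b,\tilde b)$ consists of a $(0,1)$-form and a $(1,0)$-form. We call $W,\Gamma,\bb$ the \textit{sources}. The datum is $(A,c,\ep)$-\textit{admissible} if
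\begin{itemize}
\item[(A1)] $\oG$ is smooth off the diagonal, $\dbar_xK=\partial_yK=0$ and $\dbar_xR=\partial_y\widetilde R=\delta$;
\item[(A2)] $|K|\leq Ae^{-cd}$, $|\nabla_x^j\oG|\leq A\,\ud^{-1-j}e^{-cd}$ for $j\leq2$, and $|\nu|\leq A\nu_Y$, where $\nu_Y$ is the weight of $Y$;
\item[(A3)] $|W|\leq\ep\big(\log(1/\ud)+e^{-cd}\big)$, $|\nabla^j\Gamma|\leq\ep e^{-cd}$ for $j\leq8$, and $\|\bb\|_{C^3}\leq\ep$.
\end{itemize}
A \textit{variation} $\dot\sD$ is a tuple satisfying (A1) with $0$ in place of $\delta$. Given a centre $q$, let $\|\dot\sD\|_r$ be the least number that can replace both $A$ and $\ep$ in (A2) and (A3) on $\B(q,r)$.
\end{definition}

Let $\sD_X$ and $\sD^\flat$ be the data constructed above, with $\bb=0$.

\begin{lemma}\label{lem-data}
There are $A,c,C,p$ such that, for small $t$, the data $\sD_X$ and $\sD^\flat$ are $(A,c,C|t|)$-admissible. There is a universal variation $\sD^1$ on $\C$, holomorphic in $t$, with $\|\sD^1\|_r\leq Cr^p$ for $r\geq1$, such that for each fixed $L$ and each $q\in X$ we have, in the normal chart at $q$,
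$$\Big\|\sD_X-\sD^\flat-\frac{\sk(q)}M\sD^1\Big\|_r\leq C_LM^{-3/2}r^p\qquad(1\leq r\leq L\log M).$$
\end{lemma}

\begin{proof}
In the normal chart at $y$, put
$$u_y(x):=\vartheta\big(C|x|/\sqrt M\big)\,\frac{K(x,0)}{\pi xK(0,0)}.$$
Then $\dbar u_y=\delta_y+\alpha_y$ with $|\alpha_y|\leq Ce^{-c\sqrt M}$, and $R(\cdot,y)=(1-P)u_y-R\alpha_y$. The last term is $O(e^{-c\sqrt M})$ pointwise, by the $L^2$ bound for $R$ and interior estimates. Since $\diam X\leq C\sqrt M$, we obtain $|R|\leq C\ud^{-1}e^{-cd}$. The bounds for $\widetilde R$ and $T$ follow. Interior estimates for $\oD_x\oG=0$ on discs of radius $\ud/2$ give the derivatives in (A2). The flat case is similar.

Let $\zeta(w):=\vartheta(|w|/\log^2M)$ in the normal chart at $q$. Apply $\oG^\flat\oD^\flat=\delta$ to $\zeta\oG(\cdot,y)$ and use \eqref{inverse}. For $|x|,|y|\leq\frac12\log^2M$ this gives
\begin{equation}\label{resolvent}
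(\oG-\oG^\flat)(x,y)=-\int\oG^\flat(x,w)\diag\big(\zeta(\nu-\nu^\flat),0\big)(w)\,\oG(w,y)\dA(w)+O(M^{-\infty}),
\end{equation}
where the error comes from $[\oD^\flat,\zeta]$. By \eqref{chart}, $|\oG-\oG^\flat|\leq CM^{-1}(1+|x|)^p\ud^{-1}e^{-cd}$. Inserting this in \eqref{resolvent} gives the required expansion, with $\oG^1:=-\oG^\flat\diag(\eta\nu^\flat,0)\oG^\flat$. In the upper left entry only bounded kernels occur, so there is no factor $\ud^{-1}$. The error $O(M^{-\infty})$ is absorbed because $e^{-cd}\geq M^{-C_L}$ on $\B(q,L\log M)$. The derivatives of $\oG^1$ and of the remainder are estimated as before, using \eqref{inverse} and \eqref{chart}.

For the heat kernels we use the Gaussian upper bounds and the Minakshisundaram--Pleijel expansion on the fixed surface $X$, for functions and forms, with derivatives \cite{BGV,Gre}. After rescaling, the former give $p_s\leq C(s^{-1}+M^{-1})e^{-d^2/(Cs)}$. Hence
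$$\int_0^jp_s\dd s\leq C^j\big(\log(1/\ud)+e^{-d}\big).$$
They also give $|\nabla^j\Gamma|\leq C|t|e^{-d}$ for $j\leq8$, so (A3) holds. The macroscopic metric is $1-\frac12\sk(q)|z|^2+O(|z|^3)$ times the Euclidean one. For $s\leq\log^2M$ and $|x|,|y|\leq r$, the expansion therefore reads
$$p_s=p_s^\flat\Big(1+\frac{\sk(q)}MQ\Big)+O\Big(\frac{(r+s)^p}{M^{3/2}}\cdot\frac{e^{-|x-y|^2/(8s)}}s\Big)+O(M^{-\infty}),$$
where $Q$ is a universal polynomial in $x,\overline x,y,\overline y,s$ and $|x-y|^2/s$. The same holds for forms at $s=1$, with derivatives. We integrate in $s$ and sum over $j$; the terms with $j>\log^2M$ are negligible for small $t$. This gives the expansions of $W$ and $\Gamma$.
\end{proof}

\section{A renormalized determinant}

In this section, $\sD$ is an $(A,c,\ep)$-admissible datum on $U$. Its sources are supported, in each variable, in a compact set $\Sigma$ with $\B(\Sigma,4)\subset U$. Let $|\Sigma|$ be the area of $\B(\Sigma,1)$. Let $H$ be the Hilbert space of pairs $\ba=(a,\tilde a)$, consisting of a $(0,1)$-form and a $(1,0)$-form of Sobolev class $H^3$ supported in $\Sigma$. Constants depend only on $A$, $c$ and the bounded geometry.

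For $\ba\in H$, consider the operator $B$ on $L^2(U,V)$ given by
$$B:=\oG\oV,\qquad\oV:=-\begin{pmatrix}0&\tilde a\\ a&0\end{pmatrix}.$$
We shall see that $\|B\|_3<\infty$ and that the limit
$$\pv(B):=\lim_{r\to0}\iint_{d(x,y)>r}\tr\big(B(x,y)B(y,x)\big)\dA(x)\dA(y)$$
exists. Define
$$D(\ba):={\det}_3(1+B)\exp\Big(-\frac12\pv(B)-\frac1\pi\int a\tilde a\dA\Big).$$
When $D(\ba)\neq0$, let $\oG_\ba:=(1+B)^{-1}\oG$, with first row $(K_\ba,R_\ba)$.

\begin{lemma}\label{lem-det}
For $m\geq0$ and $u_i,v_i\in L^2$ supported in $\B(\Sigma,3)$,
$$\Big|D(\ba)\det\big(\langle K_\ba v_j,u_i\rangle\big)_{i,j\leq m}\Big|\leq C^me^{C|\Sigma|+C\|\ba\|^2}\prod_i\|u_i\|\,\|v_i\|.$$
\end{lemma}

\begin{proof}
The left side involves only the restriction of $\oG$ to $\B(\Sigma,3)^2$. We may thus multiply $\oG$ in both variables by a smooth cutoff supported in $\B(\Sigma,4)$. Let $\alpha_q:=\|\ba\|_{C^1(\B(q,2))}$, so that $\sum\alpha_q^2\leq C\|\ba\|^2$. For dyadic $r\leq1$, let $B_{q,r}$ have kernel $(\vartheta(d/r)-\vartheta(2d/r))\oG\theta_q\oV$. By (A2),
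\begin{equation}\label{dyadic}
\|B_{q,r}\|\leq C\alpha_qr,\qquad\|B_{q,r}\|_2\leq C\alpha_q,\qquad\|B_{q,r}\|_1\leq C\alpha_q/r.
\end{equation}
For the last bound, note that $H_0^2\to L^2$ is Hilbert--Schmidt on a disc. Hence a kernel $k$ supported in a product of discs of radius $O(r)$ satisfies $\|k\|_1\leq C\sum_{j\leq2}r^j\|\nabla_x^jk\|_{L^2}$. Splitting the variable $y$ cuts $B_{q,r}$ into $O(r^{-2})$ such kernels, each of trace norm $O(\alpha_qr)$. In the same way, $(1-\vartheta(d))\oG\theta_q\oV$ has trace norm $O(\alpha_q)$.

Let $r_q$ be the largest dyadic number below $r_*/(1+\alpha_q)$, where $r_*$ is a small constant. Put
$$B':=\sum_q\sum_{r\leq r_q}B_{q,r},\qquad B'':=B-B'.$$
The set $\Lambda$ splits into a bounded number of classes on each of which the first sum is block diagonal. By \eqref{dyadic} we have $\|B_{q,r}\|_3\leq C\alpha_qr^{1/3}$. Therefore, for $r_*$ small,
$$\|B'\|\leq\frac12,\qquad\|B'\|_3^3\leq C\sum_q\alpha_q^3r_q\leq C\|\ba\|^2,\qquad\|B''\|_1\leq C\sum_q\frac{\alpha_q}{r_q}\leq C\big(|\Sigma|+\|\ba\|^2\big).$$

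Next we bound $\pv(B')$. The terms containing $KT$ are absolutely integrable. By (A1), (A2) and the maximum principle, $R(x,y)=1/(\pi(x-y))+O(1)$ near the diagonal. Consider
$$\iint R(x,y)R(y,x)\,\vartheta(d/r_q)\vartheta(d/r_{q'})\,(\theta_qa)(y)\,(\theta_{q'}a)(x)\dA(x)\dA(y).$$
For fixed $x$, replace $R(x,y)R(y,x)$ by $-1/(\pi(x-y))^2$, replace $(\theta_qa)(y)$ by $(\theta_qa)(x)$, and replace $d$ by the distance for the metric frozen at $x$. Each step changes the integrand by $O(\alpha_q\alpha_{q'}/d)$, and the resulting integrand has angular mean zero. Thus the principal value exists and is $O(\alpha_q\alpha_{q'})$. It vanishes unless $d(q,q')\leq C$. The terms with $\widetilde R$ are analogous, so $|\pv(B')|\leq C\|\ba\|^2$. The argument also shows that $\pv$ does not depend on the conformal metric used to define $d$.

Since $B''$ is of trace class with bounded kernel, $\tr(B^2-B'^2)=\pv(B)-\pv(B')$. With $S:=(1+B')^{-1}B''$ we get
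$${\det}_3(1+B)e^{-\pv(B)/2}={\det}_3(1+B')\det(1+S)\,e^{-\tr B''-\pv(B')/2}.$$
Now $|\det_3(1+B')|\leq\exp(C\|B'\|_3^3)$ and $\oG_\ba=(1+S)^{-1}(1+B')^{-1}\oG$, with $\|\oG\|\leq C$. Finally,
$$|\det(1+S)|\,\big\|\wedge^m(1+S)^{-1}\big\|\leq e^{\|S\|_1},$$
because the left side is the product of all but the $m$ smallest singular values of $1+S$. The lemma follows.
\end{proof}

The identities $\oG_\ba=\oG-\oG\oV\oG_\ba=\oG-\oG_\ba\oV\oG$ and (A1) give
\begin{equation}\label{holo}
\dbar_xK_\ba=a(x)K_\ba,\qquad\partial_yK_\ba=\tilde a(y)K_\ba.
\end{equation}
In particular $K_\ba$ is continuous. For $x,y\in\Sigma^m$, put
$$\rho_m(x,y):=D(\ba)\det\big(K_\ba(x_i,y_j)\big),\qquad w_m(x):=\sum_{I\subset\{1,\dots,m\}}(-1)^{m-|I|}\exp\sum_{i\neq j\in I}W(x_i,x_j),$$
and define
$$\oF(\ba):=\sum_{m\geq0}\frac1{m!}\int_{\Sigma^m}\rho_m(x,x)\,w_m(x)\prod_i\nu(x_i)\dA(x_i).$$
Note that $w_m(x)=0$ as soon as one $x_i$ is outside the support of $W$. Hence $\oF$ does not depend on the choice of $\Sigma$. It depends on the metrics only through the datum.

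\begin{proposition}\label{prop-F}
If $\ep$ is small enough, then $\oF$ extends to an entire function on $H$, holomorphic in the datum, and $|\oF(\ba)|\leq e^{C|\Sigma|+C\|\ba\|^2}$.
\end{proposition}

\begin{proof}
Let $\alpha(x):=\sup_{\B(x,4)}|\ba|$. On $\B(x,3)$ we can solve $\dbar\psi=a$ with $|\psi|\leq C\alpha(x)$. If $\dbar u=au$, then $e^{-\psi}u$ is holomorphic. This has two consequences. First, for $x'\in\B(x,2)$,
$$|u(x')|\leq Ce^{C\alpha(x)}\|u\|_{L^2(\B(x',1))}.$$
Second, if $u$ vanishes at distinct points $x_j$, then division by a Blaschke product on a coordinate disc of radius $3/2$ gives
$$|u(x)|\leq Ce^{C\alpha(x)}\prod_j\ud(x,x_j)\sup_{\B(x,2)}|u|.$$
Analogous statements hold for $\partial u=\tilde au$.

By \eqref{holo} and antisymmetry, we can apply the second bound to $\rho_m$ in $x_1$, with zeros $x_2,\dots,x_m$, then in $x_2$, with zeros $x_3,\dots,x_m$, and so on. We then apply the first bound in all variables, together with Lemma \ref{lem-det}. The result is
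$$|\rho_m(x,x)|\leq C^me^{C|\Sigma|+C\|\ba\|^2}e^{C\sum_i\alpha(x_i)}\prod_{i<j}\ud(x_i,x_j).$$

Divide $Y$ into cells $Q$ of diameter at most $1/2$, such that a ball of radius $r\geq1$ meets $O(r^2)$ cells. Let $m_Q$ be the number of points $x_i$ in $Q$. Then
$$|w_m(x)|\leq2^me^{C\ep\sum m_Q^2}\prod_{i<j}\ud(x_i,x_j)^{-2\ep},\qquad\prod_{i<j}\ud(x_i,x_j)^{1/2}\leq2^{-\sum m_Q(m_Q-1)/4},$$
$$C\sum_i\alpha(x_i)\leq\frac1{10}\sum_Qm_Q^2+C'\|\ba\|^2.$$
Since $\frac14\log2>\frac1{10}$, for small $\ep$ we obtain $|\rho_m(x,x)w_m(x)|\leq C^me^{C|\Sigma|+C\|\ba\|^2}$. Integration and summation over $m$ give the bound. It is locally uniform, so the singularities on $\{D=0\}$ are removable.
\end{proof}

The next proposition links $\oF$ to the point process.

\begin{proposition}\label{prop-anomaly}
Let $\oF$ be associated with $\sD_X$, with $t$ small, and let $\xi$ be a smooth complex function on $X$. With $f:=\xi+\overline\xi$, we have
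\begin{equation}\label{anomaly}
\bE\exp\Big(\sum_if(x_i)+\sum_{i\neq j}W(x_i,x_j)\Big)=\exp\Big(\int f\,|K(x,x)|\,\mu+\frac1{8\pi}\|f\|_D^2\Big)\oF(\dbar\xi,\partial\overline\xi).
\end{equation}
Moreover, for every $(a,\tilde a)\in H$,
\begin{equation}\label{gauge}
\oF(a+\dbar\xi,\tilde a-\partial\xi)=\oF(a,\tilde a).
\end{equation}
\end{proposition}

\begin{proof}
By analyticity and density, we may assume that $a$ and $\xi$ are smooth and small, that $\tilde a=\overline a$, and that $\xi$ is purely imaginary in \eqref{gauge}. We write $a$ for $(a,\overline a)$. Then $\oG_a=(\oD+\oV)^{-1}$ is Hermitian.

For a kernel $k$, let $[k](y)$ be the limit, as $r\to0$, of the mean of $k(x,y)$ over $|x-y|=r$. We claim that the derivative of $\log D$ in a direction $\dot a$ is
\begin{equation}\label{variation}
-2\Re\int\dot a\,j_a\dA,\qquad j_a:=[R_a-R]+\frac{\overline a}\pi.
\end{equation}
Indeed,
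$$\oG_a-\oG=-B\oG+B^2(1+B)^{-1}\oG.$$
The last term equals $B^2\oG-B^2(1+B)^{-1}B\oG$. Its kernel is continuous, since $B^2$ and $B\oG$ have only logarithmic singularities. The derivative of $\log\det_3(1+B)$ is $\tr\big(B^2(1+B)^{-1}\oG\dot\oV\big)$, which is the integral of the corresponding kernel on the diagonal. The derivative of $-\frac12\pv(B)$ is $-\int\tr\big((B\oG)(y,y)\dot\oV(y)\big)\dA$, where $(B\oG)(y,y)$ is a principal value. The upper right entry of $B\oG$ is $-RaR+K\overline aT$, and the second term is continuous. By (A1), the mean of $R(x,w)$ over $|x-y|=r$ is $R(y,w)$ when $|w-y|>r$, and is $O(1)$ when $|w-y|<r$. So the principal value of $RaR$ at $(y,y)$ is $[RaR](y)$. The lower left entry gives the complex conjugate. This proves \eqref{variation}.

Let a superscript $f$ indicate that $\nu$ is replaced by $e^f\nu$. We have
$$\oD+\oV_{a+\dbar\xi}=\diag(e^{-\overline\xi},e^\xi)\,(\oD^f+\oV_a)\,\diag(e^{-\xi},e^{\overline\xi}).$$
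Taking inverses,
\begin{equation}\label{conj}
K_{a+\dbar\xi}(x,y)=e^{\xi(x)+\overline{\xi(y)}}K_a^f(x,y),\qquad R_{a+\dbar\xi}(x,y)=e^{\xi(x)-\xi(y)}R_a^f(x,y).
\end{equation}
Since $R_a^f=1/(\pi(x-y))+O(1)$, it follows that
\begin{equation}\label{current}
j_{a+\dbar\xi}=[R_a^f-R]+\frac{\overline a}\pi+\frac{\partial f}\pi.
\end{equation}

Take $a=0$ and replace $\xi$ by $s\xi$, $0\leq s\leq1$. The kernel $R^{sf}-R=-P^{sf}R$ is smooth and holomorphic in $x$. By \eqref{inverse}, its restriction to the diagonal satisfies
$$\dbar[R^{sf}-R]=\big(e^{sf}K^{sf}(y,y)-K(y,y)\big)\nu(y).$$
This is the difference between the intensities of $\bP_N$ tilted by $e^{s\sum f(x_i)}$ and of $\bP_N$. Integrating by parts in \eqref{variation}, we find
$$\frac{\mathrm d}{\mathrm ds}\log D(s\dbar\xi)=\frac{\mathrm d}{\mathrm ds}\log\bE\big(e^{s\sum f(x_i)}\big)-\int f\,|K(x,x)|\,\mu-\frac s{4\pi}\|f\|_D^2.$$
This proves \eqref{anomaly} for $W=0$. The tilted process is determinantal, and by \eqref{conj} its correlation functions with respect to $\nu\dA$ are $\det(K_{\dbar\xi}(x_i,x_j))$. M\"obius inversion gives $\exp\sum_{i\neq j}W(x_i,x_j)=\sum_Iw_{|I|}(x_I)$, so \eqref{anomaly} follows in general.

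If $\xi$ is imaginary, then $f=0$ and $j_{a+\dbar\xi}=j_a$. Thus $D(a+\dbar\xi)/D(a)$ is independent of $a$, and it equals $1$ at $a=0$ by the preceding paragraph. By \eqref{conj}, $\det(K_a(x_i,x_j))$ is also unchanged. This gives \eqref{gauge}.
\end{proof}

We now integrate $\oF$ against a Gaussian with the possibly complex covariance $\Gamma$. Write $\Gamma=\sum_\alpha u_\alpha\otimes\tilde u_\alpha$, take independent standard complex Gaussians $\sg_\alpha$, and put
$$\ba:=\Big(\sum\sg_\alpha u_\alpha,\ \sum\overline{\sg_\alpha}\,\tilde u_\alpha\Big),\qquad\|\ba\|^2=\langle Q\sg,\sg\rangle.$$
We call this a \textit{representation} of $\Gamma$ if $Q$ is of trace class and $\|Q\|\leq1/(16C)$, with $C$ as in Proposition \ref{prop-F}. For $|\lambda|\leq2$,
\begin{equation}\label{gauss}
\bE|\oF(\bb+\lambda\ba)|\leq e^{C|\Sigma|+2C\|\bb\|^2}\det(1-8CQ)^{-1}\leq e^{C|\Sigma|+2C\|\bb\|^2+16C\tr Q}.
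\end{equation}
So $\bE\oF(\bb+\lambda\ba)$ is holomorphic for $|\lambda|<2$. By Wick's formula, its Taylor coefficients are polynomials in $\Gamma$ and do not depend on the representation. We can therefore define
$$\oZ(\sD):=\bE\oF(\bb+\ba).$$

\begin{proposition}\label{prop-Z}
There is $\ep_0>0$ such that, for $\ep\leq\ep_0$, $\oZ(\sD)$ is defined, is holomorphic in $\sD$, and satisfies
$$|\oZ(\sD)|\leq e^{C|\Sigma|+C\|\bb\|^2}.$$
Here $\bb\in H$ need not be small. If the sources vanish, then $\oZ=1$. If $U$ is a disjoint union of two open sets $U_1,U_2$, and $\oG,W,\Gamma$ vanish on $U_1\times U_2$ and $U_2\times U_1$, then $\oZ(\sD)=\oZ(\sD|_{U_1})\oZ(\sD|_{U_2})$.
\end{proposition}

\begin{proof}
View $\Gamma$ as an element of $H^3\otimes H^3$. By (A3), each piece $\theta_q(x)\Gamma(x,y)\theta_{q'}(y)$ has trace norm at most $C\ep e^{-cd(q,q')}$. Hence $\|\Gamma\|\leq C\ep$ and $\|\Gamma\|_1\leq C\ep|\Sigma|$. The singular value decomposition gives a representation with $\|Q\|\leq2\|\Gamma\|$ and $\tr Q=2\|\Gamma\|_1$. Now \eqref{gauss} gives the bound and the locally uniform convergence of the series in $\lambda$, hence the holomorphy. In the last situation, $D$, $\rho_m(x,x)$ and $w_m$ factorize, and the Gaussian fields on $U_1$ and $U_2$ can be taken independent.
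\end{proof}

\section{Cluster expansion}

For a smooth function $\zeta$, let $W_\zeta(x,y):=\zeta(x)\zeta(y)W(x,y)$, define $\Gamma_\zeta$ in the same way, and put $\sD_\zeta:=(\oG,\nu,W_\zeta,\Gamma_\zeta,\zeta\bb)$.

\begin{proposition}\label{prop-cluster}
Given $A$ and $c$, there are $\ep_1,c_1>0$ with the following property. Let $\sD$ be $(A,c,\ep_1)$-admissible on $U$, with sources supported in a compact set $\Sigma$ such that $\B(\Sigma,8)\subset U$. Then $\oZ(\sD)=\exp\sum_S\phi_S$, where $S$ runs over the finite non-empty subsets of $\Lambda$. Each $\phi_S$ is holomorphic in $\sD$, depends only on its restriction to $\B(S,6)$, and vanishes when the sources do. For every $q\in\Lambda$,
$$\sum_{S\ni q}|\phi_S|e^{c_1\diam S}\leq1.$$
\end{proposition}

\begin{proof}
Only the points $q$ for which $\B(q,2)$ meets $\Sigma$ play a role. For a set $S$ of such points and $z\in\C^S$, let $\oZ_S(z):=\oZ(\sD_\zeta)$ with $\zeta=\sum_{q\in S}z_q\theta_q$. For any variable $z$, let $\nabla_z$ denote the value at $z=1$ minus the value at $z=0$. Then
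$$\oZ(\sD)=\sum_S\Big(\prod_{q\in S}\nabla_{z_q}\Big)\oZ_S.$$

Split $S$ into its components $S_1,\dots,S_l$ for the relation $d\leq14$. The sets $U_i:=\B(S_i,6)$ are at mutual distances $d_{ij}\geq2$. For $i\neq j$, multiply $\oG,W,\Gamma$ on $U_i\times U_j$ by a parameter $s_{ij}=s_{ji}$. This preserves (A1) on $\bigcup U_i$, and it defines a function $\oZ_S(z,s)$. Let $\Theta\geq2$. On the polydisc
$$|z_q|\leq\Theta,\qquad|s_{ij}|\leq1+e^{cd_{ij}/2},$$
the datum is $(2A,c/2,C\Theta^2\ep_1)$-admissible. If $C\Theta^2\ep_1\leq\ep_0$, Proposition \ref{prop-Z} gives $|\oZ_S(z,s)|\leq e^{C|S|}$ there, with $C$ independent of $\Theta$.

For a graph $\mathscr G$ on $\{1,\dots,l\}$, put
$$w(S,\mathscr G):=\Big(\prod_{q\in S}\nabla_{z_q}\prod_{ij\in\mathscr G}\nabla_{s_{ij}}\Big)\oZ_S(z,s),\qquad\text{with }s_{ij}=0\text{ for }ij\notin\mathscr G.$$
Then $\oZ(\sD)=\sum_{S,\mathscr G}w(S,\mathscr G)$. By Proposition \ref{prop-Z}, $w(S,\mathscr G)$ factorizes over the connected components of $\mathscr G$. Let $w(S)$ be the sum of $w(S,\mathscr G)$ over connected graphs, and call two sets \textit{compatible} if their distance exceeds $14$. We obtain the polymer representation
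$$\oZ(\sD)=\sum_{\mathscr S}\prod_{S\in\mathscr S}w(S),$$
where $\mathscr S$ runs over the families of pairwise compatible non-empty sets.

Cauchy's formula gives $|w(S,\mathscr G)|\leq(C/\Theta)^{|S|}\prod_{ij\in\mathscr G}e^{-cd_{ij}/2}$. Let $\ell(S)$ be the least length of a tree with vertex set $S$. For connected $\mathscr G$ we have $\sum_{ij\in\mathscr G}d_{ij}\geq\ell(S)-14|S|$. Also $\prod_{i<j}(1+e^{-cd_{ij}/4})\leq e^{C|S|}$. Hence
$$|w(S)|\leq(C/\Theta)^{|S|}e^{-c\ell(S)/4}.$$
There are at most $4^m$ rooted plane trees with $m$ vertices, so the sum of $e^{-c\ell(S)/8}$ over the sets $S\ni q$ with $|S|=m$ is at most $C^m$. Put $c_1:=c/8$ and $h(S):=c_1(\ell(S)+14)$. Choosing $\Theta$ large and then $\ep_1$ small, we get for every $S$
$$\sum_{S'\text{ incompatible with }S}|w(S')|e^{|S'|+h(S')}\leq|S|.$$

Under this condition, the theorem of Koteck\'y--Preiss \cite{KP} states that $\oZ(\sD)$ is the exponential of a sum of terms $\phi(\mathscr C)$. They are indexed by the clusters $\mathscr C$, that is, the families of sets connected under incompatibility. Each $\phi(\mathscr C)$ is holomorphic in the weights $w(S')$, $S'\in\mathscr C$, depends only on them, and vanishes with them. Moreover,
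$$\sum_{\mathscr C\text{ incompatible with }S}|\phi(\mathscr C)|\exp\sum_{S'\in\mathscr C}h(S')\leq|S|.$$
Let $\phi_S$ be the sum of $\phi(\mathscr C)$ over the clusters with union $S$. For such a cluster, $c_1\diam S\leq\sum_{S'\in\mathscr C}h(S')$. Applying the last bound to $\{q\}$ finishes the proof.
\end{proof}

We write $\log\oZ:=\sum\phi_S$. In particular, $|\log\oZ|\leq CM$ for such data on $X$.

We shall use the expansion through the response of $\log\oZ$ to a local perturbation. A \textit{probe} at $q$ is a pair $\fp=(\psi,\boldsymbol\gamma)$, where $\psi$ is a smooth function and $\boldsymbol\gamma$ is a pair of smooth forms like $\bb$, all supported in $\B(q,3)$. Let $\|\fp\|$ be its $C^8$ norm. A \textit{cutoff} is a compactly supported function $\zeta$ whose $C^8$ norm is bounded by a fixed constant and whose support has its $8$-neighbourhood in $U$. An example is $\zeta_r:=\sum_{d(q',q)\leq r+2}\theta_{q'}$, provided $\B(q,r+12)\subset U$. For $\lambda\in[0,1]$, define
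$$J(\sD,\zeta;\fp):=\frac{\mathrm d}{\mathrm d\sigma}\Big|_{\sigma=0}\log\oZ\big(\oG,\nu,W_{\lambda\zeta+\sigma\psi},\Gamma_{\lambda\zeta+\sigma\psi},\zeta\bb+\sigma\boldsymbol\gamma\big).$$
This is linear in $\fp$, and it does not depend on the choice of $\Lambda$ and $\theta_q$.

\begin{lemma}\label{lem-local}
Let $\sD$ be $(A,c,\ep)$-admissible with $\ep$ small enough, and let $\|\fp\|\leq1$. The following hold uniformly in $\lambda$.
\begin{enumerate}
\item We have $|J(\sD,\zeta;\fp)|\leq C$. If $\zeta=\zeta'$ on $\B(q,r)$, then
$$|J(\sD,\zeta;\fp)-J(\sD,\zeta';\fp)|\leq Ce^{-c_1r}.$$
\item Let $r_0\geq1$ be an integer and let $\dot\sD$ be a variation with $\|\dot\sD\|_r\leq\varsigma r^p$ for $1\leq r\leq r_0+12$. Let $I_r(\dot\sD)$ be the derivative of $J(\sD+\sigma\dot\sD,\zeta_r;\fp)$ at $\sigma=0$. Then for $r\leq r_0$,
$$|I_r(\dot\sD)|\leq C\varsigma,\qquad|I_r(\dot\sD)-I_{r-1}(\dot\sD)|\leq C\varsigma r^pe^{-c_1r}.$$
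If $\varsigma r_0^p$ is small enough, then
$$J(\sD+\dot\sD,\zeta_{r_0};\fp)=J(\sD,\zeta_{r_0};\fp)+I_{r_0}(\dot\sD)+O(\varsigma^2).$$
\end{enumerate}
\end{lemma}

\begin{proof}
We use Proposition \ref{prop-cluster} with $2A$ in place of $A$. In the definition of $J$, the term $\phi_S$ depends on $\sigma$ only if $S$ meets $\B(q,9)$. It is the same for $\zeta$ and $\zeta'$ if $\B(S,6)\subset\B(q,r)$. The remaining sets have diameter at least $r-15$. Cauchy's estimate in $\sigma$ gives (1).

For (2), let $h_r(\sigma):=J(\sD+\sigma\dot\sD,\zeta_r;\fp)-J(\sD+\sigma\dot\sD,\zeta_{r-1};\fp)$, omitting the second term when $r=1$. It depends only on the data in $\B(q,r+12)$. By (1), it is holomorphic and $O(e^{-c_1r})$ on a disc of radius $c/(\varsigma r^p)$. Thus
$$|h_r'(0)|\leq C\varsigma r^pe^{-c_1r},\qquad|h_r(1)-h_r(0)-h_r'(0)|\leq C\varsigma^2r^{2p}e^{-c_1r},$$
the second bound being valid when the radius exceeds $2$. Summing over $r$ proves (2).
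\end{proof}

\section{Comparison with the flat model}

From now on $|t|\leq t_0$, where $t_0$ is small enough for the previous section to apply to $\sD_X$, to $\sD^\flat$ and to the datum of the round sphere. Write $J_X(\fp):=J(\sD_X,1;\fp)$.

\begin{proposition}\label{prop-flat}
There are universal holomorphic functions $g_0,g_1$, vanishing at $0$, such that
$$\log\oZ(\sD_X)=Mg_0(t)+\chi g_1(t)+O(M^{-1/2}).$$
Moreover, $|J_X(0,\boldsymbol\gamma)|\leq CM^{-1}\|\boldsymbol\gamma\|_{C^8}$ for every probe $(0,\boldsymbol\gamma)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-local}, the limits
$$J^\flat(\fp):=\lim_{r\to\infty}J(\sD^\flat,\zeta_r;\fp),\qquad J^1(\fp):=\lim_{r\to\infty}I_r(\sD^1)$$
exist in the flat model, with an exponential rate. They are universal and holomorphic in $t$. The first does not depend on the choice of the cutoffs. Translations and the map $x\mapsto-x$ lift to isometries of the flat line bundle, so $J^\flat$ is a distribution invariant under these maps. Since $x\mapsto-x$ changes the sign of a constant $1$-form,
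$$J^\flat(\psi,\boldsymbol\gamma)=j_0\int\psi\dA$$
for a universal function $j_0(\lambda,t)$.

Let $\fp$ be a probe at $q\in X$, and take $r_0$ of order $L\log M$ with $L$ large. By Lemma \ref{lem-local}(1), inserting the cutoff $\zeta_{r_0}$ of the normal chart changes $J_X(\fp)$ by $O(M^{-2}\|\fp\|)$. Since $\oZ$ depends on the metrics only through the datum, the resulting quantity can be computed on $\C$. Apply Lemma \ref{lem-local}(2) to $\dot\sD=\sD_X-\sD^\flat$ with $\varsigma=C/M$. Lemma \ref{lem-data} and the linearity of $I_{r_0}$ give
\begin{equation}\label{response}
J_X(\fp)=j_0\int\psi\dA+\frac{\sk(q)}MJ^1(\fp)+O\big(M^{-3/2}\|\fp\|\big).
\end{equation}
This proves the second assertion.

To identify $J^1(\psi,0)$, apply \eqref{response} to the round sphere with $\oL=\mathcal O(1)$. By $\mathrm{SU}(2)$-invariance, the left side is $j^{(M)}\int\psi\,\mu$ for a number $j^{(M)}$ independent of $\psi$. Taking one $\psi$ with non-zero integral and using \eqref{chart}, we see that $j^{(M)}=j_0+\sk j_1/M+O(M^{-3/2})$ for a universal $j_1(\lambda,t)$. Then, for every $\psi$,
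$$J^1(\psi,0)=j_1\int\psi\dA-\frac{j_0}2\int|x|^2\psi\dA.$$
Returning to a general $X$, and using that $\sk-\sk(q)=O(M^{-1/2})$ on $\B(q,3)$, we obtain
$$J_X(\theta_q,0)=\int\theta_q\Big(j_0+\frac\sk Mj_1\Big)\mu+O(M^{-3/2}).$$
The sum of the left side over the $O(M)$ points $q\in\Lambda$ is $\frac{\mathrm d}{\mathrm d\lambda}\log\oZ((\sD_X)_\lambda)$. By the Gauss--Bonnet formula, the sum of the right side is $Mj_0+2\pi\chi j_1+O(M^{-1/2})$. Integration over $\lambda\in[0,1]$ completes the proof.
\end{proof}

Let $\oZ_X(\bb)$ be the value of $\oZ$ when the last entry of $\sD_X$ is replaced by $\bb$. Gauge invariance shows that a slowly varying $\bb$ has almost no effect.

\begin{proposition}\label{prop-background}
Let $\bb$ be smooth, with macroscopic $C^8$ norm at most $\fn$. There is $c_2>0$ such that
$$\big|\log\oZ_X(\bb)-\log\oZ_X(0)\big|\leq C(\fn+\fn^2)M^{-1/2}\qquad\text{if }\fn\leq c_2\sqrt M.$$
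For every $\fn$, we have $|\oZ_X(\bb)/\oZ_X(0)|\leq e^{CM+C\fn^2}$.
\end{proposition}

\begin{proof}
In the rescaled metric, $\|\bb\|_{C^8}\leq C\fn M^{-1/2}$ and $\|\bb\|_H\leq C\fn$. The last assertion thus follows from Propositions \ref{prop-Z} and \ref{prop-cluster}.

For the first, take $\lambda=1$ and $0\leq s\leq1$. Then $\frac{\mathrm d}{\mathrm ds}\log\oZ_X(s\bb)$ is the sum over $q\in\Lambda$ of the responses to the probes $(0,\theta_q\bb)$ in the background $s\bb$. Choose $\xi_q$, with macroscopic $C^9$ norm at most $C\fn$, such that
$$\bb_q:=(b+\dbar\xi_q,\ \tilde b-\partial\xi_q)$$
vanishes at $q$. By \eqref{gauge}, we may replace the background $s\bb$ by $s\bb_q$ in the $q$-th term. For $r\geq1$, the $C^3$ norm of $\bb_q$ on $\B(q,r)$ is at most $C\fn r/M$. We apply Lemma \ref{lem-local}(2) with $p=1$, $\varsigma=C\fn/M$ and $r_0=\lceil\diam X\rceil$; here $\varsigma r_0\leq Cc_2$ is small. It shows that the $q$-th term differs from $J_X(0,\theta_q\bb)$ by $O(\fn^2M^{-3/2})$. By Proposition \ref{prop-flat}, $J_X(0,\theta_q\bb)=O(\fn M^{-3/2})$. It remains to sum over $q$ and integrate in $s$.
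\end{proof}

\section{Proof of the main theorem}

We first derive an exact formula for $\bE(e^{t\Ec_N})$ and then estimate its factors. Call a quantity \textit{standard} if it equals $Nh_0(t)+\chi h_1(t)+O(N^{-1/2})$, with $h_0,h_1$ universal, holomorphic and vanishing at $0$. Since $M=N-\chi/2$, Proposition \ref{prop-flat} says that $\log\oZ_X(0)$ is standard. Let $\langle\cdot,\cdot\rangle_D$ be the complex bilinear Dirichlet form, which is invariant under rescaling.

We have $G=-2\pi\int_0^\infty(p_s-M^{-1})\dd s$. Define
$$\oC:=4\pi\sum_{j\geq1}c_j\int_j^\infty(p_s-M^{-1})\dd s,\qquad\overline W:=2\pi\sum_{j\geq1}jc_j.$$
Then $tG=\frac12\oC+W-\overline W/M$. The kernel $\oC$ is smooth, and on functions of mean zero it is the operator
$$4\pi\,\frac{\tau e^{-\Delta}}{1+\tau e^{-\Delta}}\,\Delta^{-1}.$$
Write $\frac12\oC(x,x)=\overline\oC-u(x)$, where $\overline\oC$ is a constant and $u$ has mean zero. With $\mathsf c_N:=N\overline\oC+\overline WN(N-1)/M$, we get
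\begin{equation}\label{split}
t\Ec_N=\frac12\sum_{i,j}\oC(x_i,x_j)+\sum_iu(x_i)+\sum_{i\neq j}W(x_i,x_j)-\mathsf c_N.
\end{equation}

\begin{lemma}\label{lem-constants}
In every macroscopic $C^j$ norm, $u=-t(\varrho-\bar\varrho)+O(|t|/M)$. The quantities
$$-\mathsf c_N-\frac t2N\log N+t\bar\varrho N\qquad\text{and}\qquad\frac12\log{\det}'(1+\tau e^{-\Delta})-\frac12\log(1+t)$$
are standard, where $\det'$ is taken over functions of mean zero.
\end{lemma}

\begin{proof}
Let $\hat p_s$ be the macroscopic heat kernel. For all $s>0$, in every $C^j$ norm,
$$\hat p_s(x,x)=\frac1{4\pi s}+\frac{\sk(x)}{12\pi}+O(s).$$
Hence, for all $r>0$ and a function $h$ independent of $r$,
$$2\pi\int_r^\infty(\hat p_s(x,x)-1)\dd s=-\frac12\log r+h(x)+2\pi r\Big(1-\frac{\sk(x)}{12\pi}\Big)+O(r^2).$$
As $y\to x$ with $r$ small and fixed, the heat kernel expansion gives
$$2\pi\int_0^r\hat p_s(x,y)\dd s=-\log\dist(x,y)+\frac12\log(4r)-\frac{\gamma_E}2+O(r)+o(1),$$
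where $\gamma_E$ is Euler's constant. Comparing with $G$ and letting $r\to0$, we find $h=\gamma_E/2-\log2-\varrho$. Now take $r=j/M$, multiply by $c_j$ and sum. For a universal function $h_*$,
$$\frac12\oC(x,x)=-\frac t2\log M+t\varrho(x)+h_*(t)+\frac{\overline W}M\Big(1-\frac{\sk(x)}{12\pi}\Big)+O(|t|M^{-2}).$$
This gives the expansion of $u$, and also
$$-\mathsf c_N=\frac t2N\log M-t\bar\varrho N-Nh_*(t)-\overline W\frac{N^2}M+\frac{\chi\overline W}6+O(M^{-1}).$$
Since $N\log M=N\log N-\chi/2+O(1/N)$ and $N^2/M=N+\chi/2+O(1/N)$, the first quantity is standard. For the second, we use
$$\log{\det}'(1+\tau e^{-\Delta})=\sum_{j\geq1}\frac{c_j}j\big(\tr e^{-j\Delta}-1\big),\qquad\tr e^{-j\Delta}=\frac M{4\pi j}+\frac\chi6+O(j/M),$$
together with $\sum c_j/j=\log(1+\tau)=-\log(1+t)$.
\end{proof}

Let $v_N$ be the solution with mean zero of $\Delta v_N=4\pi(|K(x,x)|-N/M)$. By \eqref{tyz}, $v_N=v+O(1/M)$ in macroscopic norms. Put
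$$y:=u+v_N,\qquad u_1:=u+\tau e^{-\Delta}y.$$
Let $\varepsilon_1,\dots,\varepsilon_g$ be an orthonormal basis of the harmonic $(0,1)$-forms. Their macroscopic norms are bounded, since the $L^2$ norm of $1$-forms is invariant under rescaling. For a standard Gaussian vector $\sg\in\C^g$, put
$$\bb(\sg):=\frac12(\dbar u_1,\partial u_1)+\sqrt{-\pi\tau}\,\Big(\sum_{\alpha\leq g}\sg_\alpha\varepsilon_\alpha,\ \sum_{\alpha\leq g}\overline{\sg_\alpha}\,\overline{\varepsilon_\alpha}\Big).$$

\begin{proposition}\label{prop-exact}
If $t_0$ is small enough, then for $|t|\leq t_0$,
$$\bE(e^{t\Ec_N})=e^{-\mathsf c_N}\,{\det}'(1+\tau e^{-\Delta})^{1/2}\exp\Big(\frac{\langle y,(1+\tau e^{-\Delta})y\rangle_D-\|v_N\|_D^2}{8\pi}\Big)\,\bE\oZ_X(\bb(\sg)).$$
\end{proposition}

\begin{proof}
Let $\Pi:=\sum_{\alpha\leq g}\varepsilon_\alpha\otimes\overline{\varepsilon_\alpha}$. Joining a representation of $\Gamma$ with the Gaussian part of $\bb(\sg)$ gives a representation of $\Gamma-\pi\tau\Pi$, for which $\|Q\|\leq C|t|$. So $\bE\oZ_X(\bb(\sg))$ is the Gaussian mean of $\oF$ with centre $\frac12(\dbar u_1,\partial u_1)$ and covariance $\Gamma-\pi\tau\Pi$. In particular, it is holomorphic in $t$. The left side is holomorphic for $\Re t>-1$, because the density of $\bP_N$ is at most $C_N\prod_{i<j}\ud(x_i,x_j)^2$. It is therefore enough to consider real $t<0$, for which $\tau>0$.

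Let $\phi$ be the smooth real centred Gaussian field with covariance $\oC$. By \eqref{split},
$$\bE(e^{t\Ec_N})=e^{-\mathsf c_N}\,\bE_\phi\,\bE\exp\Big(\sum_i(\phi+u)(x_i)+\sum_{i\neq j}W(x_i,x_j)\Big).$$
For $f$ of mean zero, $\int f|K(x,x)|\mu=\langle f,v_N\rangle_D/(4\pi)$. By \eqref{anomaly}, the inner expectation is
$$\exp\Big(\frac{\|\phi+y\|_D^2-\|v_N\|_D^2}{8\pi}\Big)F(\phi+u),\qquad F(f):=\oF(\dbar\xi,\partial\overline\xi),$$
where $\xi$ is any smooth function with real part $f/2$.

We absorb the exponential into the Gaussian measure, one eigenfunction of $\Delta$ at a time. The new covariance is
$$\oC':=\Big(\oC^{-1}-\frac\Delta{4\pi}\Big)^{-1}=4\pi\tau e^{-\Delta}\Delta^{-1},$$
the new mean is $\oC'\Delta y/(4\pi)=\tau e^{-\Delta}y$, and the normalization produces the determinant and the exponential in the statement. What remains is the mean of $F(\phi_1+u_1)$, where $\phi_1$ is centred with covariance $\oC'$.

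Take an independent copy $\phi_2$ of $\phi_1$ and choose $\xi:=(\phi_1+i\phi_2+u_1)/2$. If $e_\alpha$ is a real normalized eigenfunction of $\Delta$ with eigenvalue $\lambda_\alpha>0$, then the forms $\varepsilon_\alpha:=\dbar e_\alpha/\sqrt{\lambda_\alpha/2}$ are orthonormal eigenforms, and they span the orthogonal complement of the harmonic forms. Thus
$$\frac12\dbar(\phi_1+i\phi_2)=\sum_{\lambda_\alpha>0}\sqrt{\pi\tau e^{-\lambda_\alpha}}\;\sg_\alpha\varepsilon_\alpha$$
with independent standard complex Gaussians $\sg_\alpha$. Together with its conjugate, this is another representation of $\Gamma-\pi\tau\Pi$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The macroscopic $C^8$ norm of $\bb(\sg)$ is at most $\fn:=C|t|^{1/2}(1+|\sg|)$. On the event $\fn\leq c_2\sqrt M$, Proposition \ref{prop-background} gives
$$\Big|\frac{\oZ_X(\bb(\sg))}{\oZ_X(0)}-1\Big|\leq CM^{-1/2}(\fn+\fn^2)e^{C\fn},$$
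whose mean is $O(M^{-1/2})$. On the complement, $|\sg|^2\geq cM/|t|$ and the ratio is at most $e^{CM+C\fn^2}$. For small $t_0$, this part contributes at most $Ce^{CM-cM/|t|}=O(e^{-M})$. Hence
$$\bE\oZ_X(\bb(\sg))=\oZ_X(0)\big(1+O(M^{-1/2})\big).$$
By Propositions \ref{prop-cluster} and \ref{prop-exact}, $\bE(e^{t\Ec_N})\neq0$ for $|t|\leq t_0$ and $N$ large.

Since $y=v-t(\varrho-\bar\varrho)+O(1/M)$ in macroscopic norms, we have, up to $O(1/M)$,
\begin{align*}
\langle y,(1+\tau e^{-\Delta})y\rangle_D-\|v_N\|_D^2&=\frac{\langle v-t\varrho,v-t\varrho\rangle_D}{1+t}-\|v\|_D^2\\
&=t\|\varrho\|_D^2-\frac t{1+t}\|v+\varrho\|_D^2.
\end{align*}
The other factors in Proposition \ref{prop-exact} are given by Lemma \ref{lem-constants} and Proposition \ref{prop-flat}. Collecting the standard terms defines $f_0$ and $f_1$. All the logarithms used are holomorphic and vanish at $t=0$. This ends the proof.
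\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-clt}]
The cumulant $\kappa_{k,s}$ is the $k$-th derivative of $\log\bE(e^{t\Ec_N})$ at $t=s$. For $k\geq2$ and $|s|\leq t_0/2$, Theorem \ref{thm-main} and Cauchy's estimate give $|\kappa_{k,s}-f_0^{(k)}(s)N|\leq C^kk!$. Comparison with \eqref{wu} gives the value of $f_0''(0)$, which is positive. This proves (1) for $t_1$ small.

It follows that the $k$-th cumulant of $Y_{N,s}$ is at most $k!\,\Xi^{2-k}$ in absolute value for $k\geq3$, with $\Xi=c\sqrt N$. For a centred variable $Y$ of variance $1$ satisfying this condition with $\Xi$ large, the results of Saulis--Statulevi\v cius \cite[Chapter 2]{SS} (see also \cite{DJS}) give
$$\sup_x|\bP(Y\leq x)-\Phi(x)|\leq\frac C\Xi,\qquad\Big|\log\frac{\bP(\pm Y\geq x)}{1-\Phi(x)}\Big|\leq C\,\frac{1+x^3}\Xi\quad(0\leq x\leq c\,\Xi).$$
These are (2) and (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-sphere}]
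Take $\oL=\mathcal O(1)$ with the Fubini--Study metric. Then $G(x,y)=\log|x-y|-\log2+\frac12$, and $\bP_N$ is proportional to $\prod_{i<j}|x_i-x_j|^2\,\sigma^{\otimes N}$. If $Z_N(\beta)$ is the quantity inside the logarithm, then
$$Z_N(2+2t)=Z_N(2)\,e^{t(\log2-1/2)N(N-1)}\,\bE(e^{t\Ec_N}).$$
Orthogonality of the monomials gives $Z_N(2)=2^{N(N-1)}(N!)^{-N}\prod_{k<N}(k!)^2$. By the Stirling and Barnes expansions,
$$\log Z_N(2)=\Big(\log2-\frac12\Big)N^2-\frac12N\log N+\frac N2\log\frac\pi2-\frac16\log N+\mathrm{const}+O(N^{-1}).$$
We conclude by Theorem \ref{thm-main}.
\end{proof}

\section{Remark on the range of the results}\label{sec-rem}

The growth $C^kk!$ of the cumulants is the best possible. Fix $N$ so large that $\oL^n$ is very ample. The two-point function of $\bP_N$ then vanishes exactly to second order on the diagonal, and $G$ is bounded above. Hence $\bE(e^{t\Ec_N})=\infty$ for $t\leq-2$. The series $\sum\kappa_{k,0}t^k/k!$ therefore has radius of convergence at most $2$, that is, $\limsup_k(|\kappa_{k,0}|/k!)^{1/k}\geq1/2$.

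Our method is perturbative around the determinantal point. The radius $t_0$ is not explicit, our proof lets it depend on $(X,\oL,\fh)$, and we prove nothing for $\beta$ far from $2$. Analyticity for all $\beta>0$ is not expected, since the plasma is believed to crystallize at low temperature. The smoothness of $\fh$ is used in Lemma \ref{lem-data}, and Proposition \ref{prop-anomaly} is specific to complex dimension one. Singular metrics and manifolds of higher dimension are not treated here.

\end{document}
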